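\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}

\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\vN}{\operatorname{vN}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\title{The topological type of the space of von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The von Neumann algebras on a separable infinite-dimensional Hilbert space
form a Polish space for the Effros--Mar\'echal topology. We prove that this
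space is homeomorphic to $\ell^2$, and that so is its subspace of factors.
The proof rests on a recognition theorem for sets of extreme points in which
segments can be approximated. It also applies to the subalgebras of any
properly infinite, McDuff or diffuse injective algebra, and to the
subrelations of an ergodic equivalence relation that is not strongly ergodic.
Finally, we give a factor with property (T) whose space of subalgebras is not
locally connected.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a von Neumann algebra with separable predual $M_*$. Its
\emph{Effros--Mar\'echal space} $\Sub(M)$ is the set of its unital von Neumann
subalgebras, with the coarsest topology for which the functions
$$N\longmapsto\|\omega|_N\|,\qquad\omega\in M_*,$$
are continuous. Two subalgebras are thus close when their unit balls are close
in the weak topology. Throughout, $H$ is a separable infinite-dimensional
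Hilbert space, and $\vN(H)=\Sub(B(H))$ is the space of all von Neumann algebras
on $H$.

Effros \cite{Effros} introduced $\vN(H)$ as a Borel space, and Mar\'echal
\cite{Marechal} studied its topology. It is Polish, as is every $\Sub(M)$; a
complete proof is given in \cite{FLMP1}. Haagerup and Winsl{\o}w
\cite{HW1,HW2} showed that taking commutants is continuous and that factors
are dense, and they turned Connes' embedding problem into a density statement
in $\vN(H)$. See \cite{AHW,FLMP2} for later developments.

The first example is $M=M_2(\bC)$. Apart from $\bC$ and $M$, a subalgebra is
given by a pair of orthogonal lines, and $\Sub(M)$ consists of a real
projective plane and two isolated points. For $M=L^\infty[0,1]$, one gets the
space of sub-$\sigma$-algebras of a standard probability space, with the
strong convergence studied by Kud\=o \cite{Kudo}.

In infinite dimension, much more is known about generic points of $\Sub(M)$
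than about its shape. The closest earlier result is due to Amrutam, Fima and
Jiang \cite[Theorem A]{AFJ}: if $M$ is finite and has a diffuse direct summand,
then every Polish space embeds in $\Sub(M)$ as a closed subset. We address the
problem of identifying $\Sub(M)$ up to homeomorphism. The corresponding problem
was solved by Curtis and Schori \cite{CS} for hyperspaces of Peano continua,
and by Ishiki \cite{Ishiki} for the Gromov--Hausdorff space. For $\vN(H)$, we
know neither a formal statement of it in print nor an earlier determination of
the homotopy type. Our main result is the following answer.

\begin{theoalph}\label{theo:main}
The space $\vN(H)$ is homeomorphic to $\ell^2$. So is the space of factors
on $H$.
\end{theoalph}

Both spaces are therefore contractible, locally contractible and
topologically homogeneous.

Let $R$ be the hyperfinite $\mathrm{II}_1$ factor. We call an algebra $P$ of
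type $\mathrm{II}_1$ \emph{McDuff} if $P\simeq P\vt R$, whether or not it is a
factor.

\begin{theoalph}\label{theo:sub}
Let $M\neq\bC$ be a von Neumann algebra with separable predual, whose type
$\mathrm{II}_1$ part is McDuff or zero. The following are equivalent:
\begin{enumerate}
\item $\Sub(M)$ is homeomorphic to $\ell^2$;
\item $\Sub(M)$ is connected;
\item every finite-dimensional direct summand of $M$ has dimension at most $1$.
\end{enumerate}
\end{theoalph}

The hypothesis holds for all properly infinite algebras and, by Connes' theorem
\cite{Connes}, for all injective ones. In particular, the space of
sub-$\sigma$-algebras of $[0,1]$ is homeomorphic to $\ell^2$. The hypothesis
cannot be removed.

\begin{theoalph}\label{theo:rigid}
There is a $\mathrm{II}_1$ factor $M$ with property (T) such that $\Sub(M)$ is
not locally connected.
\end{theoalph}

The same two behaviours occur for Kechris' space $S(E)$ of subequivalence
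relations \cite{Kechris,LeMaitre}, whose definition is recalled in
Section~\ref{sec:relations}.

\begin{theoalph}\label{theo:relations}
Let $E$ be an ergodic, measure preserving, countable Borel equivalence relation
on a non-atomic standard probability space. If $E$ is not strongly ergodic,
then $S(E)$ is homeomorphic to $\ell^2$. There is a strongly ergodic $E$ for
which $S(E)$ is not locally connected.
\end{theoalph}

Here is the idea behind the positive results. Unit balls of subalgebras are
convex sets, so they can be averaged. The average of two different ones is
never the unit ball of a subalgebra. However, the compression of $N\oplus P$
to a diagonal copy of $H$ in $H\oplus H$ produces exactly such an average, and
the diagonal embedding is a strong limit of unitaries. Thus $\vN(H)$ contains
no segment, but follows each of its chords as closely as we wish.

To make this precise, let $K$ be a compact convex subset of a normed space. We
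say that $X\subset K$ is \emph{almost convex} if, for every compact
$F\subset X$ and every $\varepsilon>0$, there is a continuous map
$\lambda:F\times F\times[0,1]\to X$ such that
$$\lambda(x,y,0)=x,\qquad\lambda(x,y,1)=y,\qquad
\|\lambda(x,y,t)-(1-t)x-ty\|\leqslant\varepsilon.$$

\begin{theoalph}[recognition]\label{theo:recognition}
A non-empty almost convex subset $X$ of $K$ is an absolute retract. If moreover
$X$ is completely metrizable, has more than one point and consists of extreme
points of $K$, then $X$ is homeomorphic to $\ell^2$.
\end{theoalph}

We deduce this from Toru\'nczyk's characterization of $\ell^2$
\cite{Torunczyk}. The argument is in the spirit of Curtis' work on boundary
sets \cite{Curtis}. A classical result of the same kind is that the extreme
boundary of the Poulsen simplex is homeomorphic to $\ell^2$ \cite{LOS}.

Section~\ref{sec:seminorms} places $\Sub(M)$ in a compact convex set, and
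Section~\ref{sec:convex} proves Theorem~\ref{theo:recognition}. We then prove
Theorem~\ref{theo:sub} (Section~\ref{sec:average}), Theorem~\ref{theo:main}
(Section~\ref{sec:factors}), Theorem~\ref{theo:rigid}
(Section~\ref{sec:rigid}) and Theorem~\ref{theo:relations}
(Section~\ref{sec:relations}). Section~\ref{sec:questions} lists what is left
open.

\section{Subalgebras and seminorms}\label{sec:seminorms}

\subsection{The ambient convex set}

Let $K(M)$ be the set of seminorms $p$ on $M_*$ such that
$p(\omega)\leqslant\|\omega\|$ for all $\omega$, with the topology of pointwise
convergence. It is compact and convex. Since its elements are $1$-Lipschitz,
$p(\omega)$ is jointly continuous in $(p,\omega)$, where $M_*$ has its norm
topology. Fix a dense sequence $(\omega_k)_{k\geqslant1}$ in the unit ball of
$M_*$. The map $p\mapsto(2^{-k}p(\omega_k))_k$ is an affine embedding of $K(M)$
in $\ell^1$, and we measure distances in this way.

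For a $\sigma$-weakly closed subspace $N$ of $M$, put
$p_N(\omega)=\|\omega|_N\|$. Then $N$ is the annihilator of
$N_\perp=\ker p_N$. Hence $N\mapsto p_N$ is injective, and it identifies
$\Sub(M)$ with a subspace of $K(M)$. We shall also use the larger subspace
$\Sub^0(M)$ of all $\sigma$-weakly closed $*$-subalgebras, unital or not,
including $\{0\}$.

\begin{lemm}\label{lemm:extreme}
Each $p_N$ is an extreme point of $K(M)$.
\end{lemm}

\begin{proof}
By the Hahn--Banach theorem, $p_N(\omega)=\dist(\omega,N_\perp)$. Suppose that
$p_N=(1-t)p+tq$ with $p,q\in K(M)$ and $0<t<1$. Then $p$ and $q$ vanish on
$N_\perp$. Being $1$-Lipschitz, both are at most $p_N$, so both equal $p_N$.
\end{proof}

A normal $*$-homomorphism $\theta$ maps a $\sigma$-weakly closed $*$-subalgebra
onto another one, and maps unit ball onto unit ball. This gives the first of
the two formulas
\begin{equation}\label{eq:formulas}
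p_{\theta(N)}(\omega)=p_N(\omega\circ\theta),\qquad
p_{N\oplus P}(\omega,\omega')=p_N(\omega)+p_P(\omega').
\end{equation}
The second holds because the unit ball of $N\oplus P$ is the product of the two
unit balls.

\subsection{Convergence}\label{sec:convergence}

We use three known facts.
\begin{itemize}
\item[(a)] The space $\Sub(M)$ is Polish \cite{Marechal},
\cite[Theorem 6.3]{FLMP1}.
\item[(b)] For a sequence $(N_j)$ in $\vN(H)$, let $\liminf N_j$ be the set of
strong$^*$ limits of bounded sequences $x_j\in N_j$. It is a von Neumann
algebra. One has $N_j\to N$ if and only if $N\subset\liminf N_j$ and
$N'\subset\liminf N_j'$ \cite[Sections 2 and 3]{HW1}.
\item[(c)] Let $\tau$ be a faithful normal tracial state on $M$, and let $E_N$
be the $\tau$-preserving conditional expectation onto $N$. Then $N_j\to N$ if
and only if $\|E_{N_j}(x)-E_N(x)\|_2\to0$ for all $x\in M$
\cite[Corollary 2.12]{HW1}.
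\end{itemize}

\section{Almost convex sets}\label{sec:convex}

In this section $X$ is a non-empty almost convex subset of $K$, and $C$ is its
closure. After rescaling, we assume that $K$ has diameter at most $1$. The
segment between two points of $X$ lies in $C$, so $C$ is convex.

\subsection{Pushing the closure into $X$}

\begin{lemm}\label{lemm:push}
There is a continuous map $h:C\times[0,1]\to C$ such that
$\|h(c,s)-c\|\leqslant s$ for all $(c,s)$, and $h(c,s)\in X$ whenever $s>0$.
\end{lemm}

\begin{proof}
We first claim that, for $x_0,\ldots,x_r\in X$ and $\varepsilon>0$, there is a
continuous map $\sigma$ from the standard simplex $\Delta^r$ to $X$ with
$$\Big\|\sigma(t_0,\ldots,t_r)-\sum t_ix_i\Big\|\leqslant\varepsilon.$$
This is clear for $r=0$. By induction, let $\sigma'$ be such a map for
$x_0,\ldots,x_{r-1}$ and $\varepsilon/2$. Choose $\lambda$ for the compact set
$\sigma'(\Delta^{r-1})\cup\{x_r\}$ and the error $\varepsilon/2$. The map
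$(u,t)\mapsto\lambda(\sigma'(u),x_r,t)$ is constant on $\{t=1\}$. It therefore
factors through the quotient map
$$\Delta^{r-1}\times[0,1]\to\Delta^r,\qquad(u,t)\mapsto((1-t)u,t),$$
and defines the required $\sigma$.

Now cover $C$ by finitely many open balls of radius $\varepsilon$, centered at
points $x_i\in X$. A subordinate partition of unity is a map $C\to\Delta^r$.
Composing it with $\sigma$ gives a continuous map $C\to X$ that moves points by
at most $2\varepsilon$. We can thus choose, for each $n\geqslant0$, a
continuous map $f_n:C\to X$ that moves points by at most $2^{-n-2}$.

Choose $\lambda_n$ for the compact set $f_n(C)\cup f_{n+1}(C)$ and the error
$2^{-n-2}$. For $t\in[0,1]$ and $s=(1-t)2^{-n}+t2^{-n-1}$, put
$$h(c,s)=\lambda_n(f_n(c),f_{n+1}(c),t).$$
These formulas agree at the points $s=2^{-n}$, and they give
$\|h(c,s)-c\|\leqslant2^{-n-1}\leqslant s$. Hence $h$ extends continuously by
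$h(c,0)=c$.
\end{proof}

Let $A$ be a non-empty closed subset of a metric space $Y$, and let
$g:A\to X$ be continuous. Since $C$ is convex, Dugundji's theorem
\cite{Dugundji} extends $g$ to a continuous map $G:Y\to C$. Then
$$y\longmapsto h\big(G(y),\min(1,\dist(y,A))\big)$$
extends $g$ and takes its values in $X$. So $X$ is an absolute retract.

\subsection{Discrete approximations}

Let $Q$ be the Hilbert cube. Toru\'nczyk's theorem \cite{Torunczyk} states that
a separable, completely metrizable absolute retract $X$ is homeomorphic to
$\ell^2$ provided that it has the following property. For every open cover
$\mathcal U$ of $X$ and every continuous map $f:\bN\times Q\to X$, there is a
continuous map $g:\bN\times Q\to X$ that is $\mathcal U$-close to $f$, and such
that the sets $g(\{n\}\times Q)$ form a discrete family in $X$. We check this
property under the additional hypotheses of Theorem~\ref{theo:recognition}.

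The function
$$\rho(x)=\min\Big(1,\sup_{U\in\mathcal U}\dist(x,X\smallsetminus U)\Big)$$
is positive and $1$-Lipschitz on $X$. If $x,y\in X$ and $\|x-y\|<\rho(x)$, then
some element of $\mathcal U$ contains both points.

Let $m$ be the midpoint of two distinct points of $X$. For $0<\delta\leqslant1$,
the compact set
$$Z_\delta=\{(1-s)c+sm:\ c\in C,\ \delta\leqslant s\leqslant1\}\subset C$$
is disjoint from $X$. Indeed, an extreme point of $K$ in $Z_\delta$ would have
to equal $m$, which is not extreme. Define $\pi:X\to C\smallsetminus X$ by
$$\pi(x)=\Big(1-\frac{\rho(x)}4\Big)x+\frac{\rho(x)}4\,m,$$
and put $g(n,q)=h(\pi(f(n,q)),s_n)$. The numbers $s_n>0$ are chosen
inductively, smaller than each of the following:
\begin{itemize}
\item $2^{-n}$;
\item the minimum of $\rho/4$ on $f(\{n\}\times Q)$;
\item the distance from $\pi(f(\{n\}\times Q))$ to
$\bigcup_{k<n}g(\{k\}\times Q)$.
\end{itemize}
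This distance is positive, since both sets are compact, the first misses $X$
and the second lies in $X$. By construction
$\|g-f\|\leqslant\frac12\rho\circ f$, so $g$ is $\mathcal U$-close to $f$.
Moreover, the compact sets $g(\{n\}\times Q)$ are pairwise disjoint.

It remains to see that they form a locally finite family. Otherwise, some
sequence $y_j=g(n_j,q_j)$ with $n_j\to\infty$ converges to a point $y\in X$.
Let $x_j=f(n_j,q_j)$. We have $\rho(y_j)\leqslant\frac32\rho(x_j)$, so
$\rho(x_j)\geqslant\rho(y)/2$ for large $j$. Then
$\pi(x_j)\in Z_{\rho(y)/8}$. But $\|\pi(x_j)-y_j\|\leqslant2^{-n_j}$, so
$y\in Z_{\rho(y)/8}$, a contradiction. This proves
Theorem~\ref{theo:recognition}.

\section{Averaging subalgebras}\label{sec:average}

\subsection{Divisible algebras}

\begin{defi}
We call $M$ \emph{divisible} if there are normal unital $*$-homomorphisms
$$\theta_{s,t}:M\oplus M\to M,\qquad 0<s\leqslant1,\quad 0\leqslant t\leqslant1,$$
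with the following property. For each $\omega\in M_*$, the map
$(s,t)\mapsto\omega\circ\theta_{s,t}$, extended by $((1-t)\omega,t\omega)$ at
$s=0$, is norm continuous on $[0,1]^2$.
\end{defi}

All the maps $\omega\mapsto\omega\circ\theta_{s,t}$ are contractions. It is
therefore enough to check the property on a set of functionals with dense
linear span.

\begin{prop}\label{prop:average}
If $M$ is divisible, then $\Sub(M)$ and $\Sub^0(M)$ are almost convex in
$K(M)$.
\end{prop}

\begin{proof}
Write $\omega_k\circ\theta_{s,t}=(a_k(s,t),b_k(s,t))$. By \eqref{eq:formulas},
$$p_{\theta_{s,t}(N\oplus P)}(\omega_k)=p_N(a_k(s,t))+p_P(b_k(s,t)).$$
Hence $\theta_{s,t}(N\oplus P)$ depends continuously on $(N,P,s,t)$. Its
distance to $(1-t)p_N+tp_P$ is at most
$$\eta(s)=\sup_t\sum_k2^{-k}
\big(\|a_k(s,t)-(1-t)\omega_k\|+\|b_k(s,t)-t\omega_k\|\big),$$
and $\eta(s)\to0$ as $s\to0$.

Given $\varepsilon>0$, choose $\delta\in(0,1]$ such that
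$\eta\leqslant\varepsilon$ on $(0,\delta]$. For $0<t<1$, put
$$\lambda(N,P,t)=\theta_{\delta t(1-t),\,t}(N\oplus P).$$
By the same estimate, $\lambda$ extends continuously by $N$ at $t=0$ and by $P$
at $t=1$, and stays within $\varepsilon$ of $(1-t)p_N+tp_P$. Its values are
unital when $N$ and $P$ are.
\end{proof}

\subsection{Three basic examples}

We use a stretching of the interval, as Dixmier and Douady did to contract the
unitary group \cite{DD}. Related deformations of $R$ were used by Popa and
Takesaki \cite{PT}.

Take $H=L^2[0,1]$ and identify $H\oplus H$ with $L^2[0,2]$. For
$0<s\leqslant1$, consider the homeomorphism $[0,1]\to[0,2]$ that is the
identity on $[0,1-s]$ and is increasing and affine on $[1-s,1]$. By change of
variables it induces a unitary $w_s:H\to H\oplus H$, which preserves real
functions. Put $w_0\zeta=(\zeta,0)$. Then
\begin{equation}\label{eq:stretch}
s\longmapsto w_s\quad\text{is strongly continuous on }[0,1].
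\end{equation}
For $s>0$ this is checked on continuous functions. At $s=0$ it follows from
$\|w_s\zeta-w_0\zeta\|\leqslant2\|\zeta1_{[1-s,1]}\|$.

\begin{lemm}\label{lemm:examples}
The algebras $B(H)$, $L^\infty[0,1]$ and $R$ are divisible.
\end{lemm}

\begin{proof}
For $B(H)$, put
$$u_{s,t}=\begin{pmatrix}\sqrt{1-t}&-\sqrt t\\ \sqrt t&\sqrt{1-t}\end{pmatrix}w_s,
\qquad\theta_{s,t}(x,y)=u_{s,t}^*(x\oplus y)u_{s,t}.$$
The vector $u_{s,t}\zeta$ is continuous on $[0,1]^2$, and
$u_{0,t}\zeta=(\sqrt{1-t}\,\zeta,\sqrt t\,\zeta)$. The required property
follows for vector functionals, and these have dense span.

For the other two algebras we use second quantization. Let $\mathfrak h$ be
the real Hilbert space $L^2([0,1];\mathbb R)$, and let
$\mathcal F(\mathfrak h)$ be one of the following tracial von Neumann algebras:
\begin{itemize}
\item the Gaussian algebra, generated by the unitaries $e^{iX(\zeta)}$, where
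$X$ is the centered Gaussian process with covariance the scalar product of
$\mathfrak h$;
\item the Clifford algebra, generated by self-adjoint elements $c(\zeta)$ that
are linear in $\zeta$ and satisfy $c(\zeta)^2=\|\zeta\|^2$.
\end{itemize}
They are isomorphic to $L^\infty[0,1]$ and to $R$ respectively. The maps $w_s$
induce trace-preserving embeddings
$$\alpha_s:D=\mathcal F(\mathfrak h)\to\mathcal F(\mathfrak h\oplus\mathfrak h),$$
which are isomorphisms for $s>0$. For each $a\in D$, the map
$s\mapsto\alpha_s(a)$ is $\|\cdot\|_2$-continuous on $[0,1]$. This follows from
\eqref{eq:stretch} for products of generators, and then by density.

There is a diffuse abelian subalgebra $A$ of
$\mathcal F(\mathfrak h\oplus\mathfrak h)$ that commutes with $\alpha_0(D)$ and
satisfies $\tau(\alpha_0(x)e)=\tau(x)\tau(e)$ for $x\in D$ and $e\in A$. In the
Gaussian case, take $A=\mathcal F(0\oplus\mathfrak h)$. In the Clifford case,
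take the algebra generated by the symmetries $ic(\zeta_{2k-1})c(\zeta_{2k})$,
where $(\zeta_k)$ is an orthonormal basis of $0\oplus\mathfrak h$. Choose
increasing projections $e_t\in A$ with $\tau(e_t)=t$, and put
$$\theta_{s,t}(x,y)=\alpha_s^{-1}\big(\alpha_0(x)(1-e_t)+\alpha_0(y)e_t\big).$$
If $\omega=\tau(a\,\cdot)$ with $a\in D$, then
$$\omega\circ\theta_{s,t}(x,y)
=\tau\Big(\alpha_s(a)\big(\alpha_0(x)(1-e_t)+\alpha_0(y)e_t\big)\Big).$$
By the Cauchy--Schwarz inequality, the right-hand side is a norm continuous
family of functionals on $[0,1]^2$. At $s=0$ it equals
$(1-t)\omega(x)+t\omega(y)$.
\end{proof}

\begin{lemm}\label{lemm:stable}
If $D$ is divisible, so is $P\vt D$ for every $P$. A countable direct sum of
divisible algebras is divisible.
\end{lemm}

\begin{proof}
In the first case, use $\mathrm{id}_P\otimes\theta_{s,t}$ and test on product
functionals. In the second, use the direct sum of the homomorphisms and test on
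functionals supported by one summand.
\end{proof}

\subsection{Proof of Theorem \ref{theo:sub}}

It is clear that (1) implies (2).

Suppose that (3) fails, so that $2\leqslant\dim Mz<\infty$ for some central
projection $z$. The set $B$ of functionals in the unit ball of $(Mz)_*$ that
vanish at $z$ is norm compact. Therefore
$$\chi(N)=\max_{\omega\in B}p_N(\omega)
=\max\{\dist(x,\bC z):\ x\in Nz,\ \|x\|\leqslant1\}$$
is continuous on $\Sub(M)$. If $Nz=\bC z$, then $\chi(N)=0$. Otherwise $Nz$
contains a non-scalar symmetry, and $\chi(N)=1$. Both values occur, so (2)
fails.

Now assume (3). The algebra $M$ is the direct sum of a properly infinite
algebra, an algebra of type $\mathrm{II}_1$, and algebras
$M_n(\bC)\otimes A_n$ with $A_n$ abelian. The first is isomorphic to its tensor
product with $B(H)$, and the second to its tensor product with $R$. Each $A_n$
is the sum of an atomic algebra and of at most one copy of $L^\infty[0,1]$. By
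Lemmas \ref{lemm:examples} and \ref{lemm:stable}, $M$ is the direct sum of a
divisible algebra $D$ and of matrix algebras. By (3), either $M=D$ or
$M=\bC\oplus D$, and $D\neq0$ since $M\neq\bC$.

If $M=D$, then $\Sub(M)$ is almost convex by Proposition~\ref{prop:average}. It
is Polish, has more than one point, and consists of extreme points by
Lemma~\ref{lemm:extreme}. So Theorem~\ref{theo:recognition} applies.

If $M=\bC\oplus D$, then $J\mapsto N=\bC1_M+J$ is a bijection from $\Sub^0(D)$
onto $\Sub(M)$, with inverse $N\mapsto N\cap D$. Let $e_J$ be the unit of $J$.
For $(c,\omega)\in\bC\oplus D_*$, we have
$$p_N(c,\omega)=|c+\omega(1_D-e_J)|+p_J(\omega),\qquad
p_J(\omega)=\min_{|c|\leqslant\|\omega\|}p_N(c,\omega).$$
When $\omega$ is positive, $\omega(e_J)=p_J(\omega)$. Hence $\omega(e_J)$ is
continuous in $J$ for every $\omega$, and the two formulas show that the
bijection is a homeomorphism. In particular $\Sub^0(D)$ is Polish, and
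Theorem~\ref{theo:recognition} applies to it as before.\qed

\begin{rema}
For $M=B(H)$ and $0<t<1$, the algebra $\lambda(N,P,t)$ is unitarily equivalent
to $N\oplus P$. So every non-empty subset of $\vN(H)$ that is stable under
unitary equivalence and direct sums is an absolute retract. If it is a
$G_\delta$, it is homeomorphic to $\ell^2$. This applies to the maximal abelian
algebras, which form a closed set by (b). It also applies to the QWEP algebras,
which form a closed set by \cite{AHW}.
\end{rema}

\section{The space of factors}\label{sec:factors}

The first assertion of Theorem~\ref{theo:main} is the case $M=B(H)$ of
Theorem~\ref{theo:sub}. The second needs another step, since a direct sum is
never a factor. We prove a parametrized form of the density of factors, which
is due to Haagerup and Winsl{\o}w \cite{HW2}.

\subsection{A factor that compresses onto a given algebra}

Let $L=H\otimes\bC^2$, and choose a unit vector $\xi\in L\otimes L$ that is
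separating for $B(L)\otimes1$. Form the infinite tensor product
$$\mathcal K=\bigotimes_{i\in\bZ}(L\otimes L,\xi),$$
with reference vector $\Omega$ and shift $S$. For $N\in\vN(H)$, let $A(N)$ be
generated by the copies of $N\vt M_2(\bC)\otimes1_L$ at all sites. By the
commutation theorem for tensor products, $A(N)'$ is generated by the copies of
$N'\otimes1\vt B(L)$. In particular, $\Omega$ is cyclic for $A(N)'$, hence
separating for $A(N)$.

Let $T$ be the shift of $\ell^2(\bZ)$, and let
$\mathcal H=\mathcal K\otimes\ell^2(\bZ)$. We denote by $W(N)$ the von Neumann
algebra on $\mathcal H$ generated by $A(N)\otimes1$ and $S\otimes T$. It is the
crossed product of $A(N)$ by the Bernoulli shift.

Finally, fix a unit vector $\xi'\in\bC^2\otimes L$. Let $V:H\to\mathcal H$ be
the isometry that sends $\zeta$ to the product vector with $\zeta\otimes\xi'$
at site $0$, with $\xi$ at the other sites, and with $\delta_0$ in
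$\ell^2(\bZ)$.

\begin{lemm}\label{lemm:wreath}
Each $W(N)$ is a factor, and $W:\vN(H)\to\vN(\mathcal H)$ is continuous. The
map $x\mapsto V^*xV$ sends the unit ball of $W(N)$ onto that of $N$.
\end{lemm}

\begin{proof}
Let $z$ be central in $W(N)$, with Fourier coefficients $a_k\in A(N)$. As $z$
commutes with $S\otimes T$, each $a_k$ commutes with $S$, so $S$ fixes
$a_k\Omega$. The powers of $S$ converge weakly to the projection onto
$\bC\Omega$, and $\Omega$ is separating. Hence each $a_k$ is a scalar.
Commutation with $a\in A(N)$ now gives $a_k(S^kaS^{-k}-a)=0$. Taking for $a$ a
non-scalar element of $M_2(\bC)$ at site $0$, we get $a_k=0$ for $k\neq0$. So
$z$ is a scalar.

By the commutation theorem for crossed products
\cite[Section X.1]{Takesaki}, the commutant $W(N)'$ is generated by
$1\otimes T$ and the diagonal operators
$$\bigoplus_{k\in\bZ}S^ka'S^{-k},\qquad a'\in A(N)'.$$
Suppose that $N_j\to N$. By (b), the elements of $N$ and $N'$ are strong$^*$
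limits of bounded sequences from $N_j$ and $N_j'$. Now $W(N)$ is generated by
operators that do not depend on $N$, together with the images of $N$ under
fixed normal representations of $B(H)$. The same holds for $W(N)'$, with $N'$
in place of $N$. Therefore $W(N)\subset\liminf W(N_j)$ and
$W(N)'\subset\liminf W(N_j)'$, and $W(N_j)\to W(N)$ by (b).

Let $a\in A(N)$ be an elementary tensor. The operator
$V^*(a\otimes1)(S\otimes T)^kV$ vanishes for $k\neq0$ and lies in $N$ for
$k=0$. Thus $V^*W(N)V\subset N$. Conversely, each $x\in N$ is the compression
of its own copy at site $0$, which has the same norm.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}

The range of $V$ has infinite codimension. By \eqref{eq:stretch}, there is
therefore a strongly continuous path $(U_s)_{s\in[0,1]}$ of isometries
$H\to\mathcal H$, with $U_0=V$ and $U_s$ unitary for $s>0$. Put
$\Phi(N,0)=N$, and $\Phi(N,s)=U_s^*W(N)U_s$ for $s>0$. By
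Lemma~\ref{lemm:wreath}, the formula
$$p_{\Phi(N,s)}(\omega)=p_{W(N)}\big(\omega(U_s^*\cdot U_s)\big)$$
holds for all $s\in[0,1]$. So $\Phi$ is continuous, and $\Phi(N,s)$ is a factor
for $s>0$. Moreover $\Phi(N,s)\to N$ as $s\to0$, uniformly in $N$.

Let $\lambda$ be given by Proposition~\ref{prop:average}. For factors $N$ and
$P$, the path
$$t\longmapsto\Phi\big(\lambda(N,P,t),\delta t(1-t)\big)$$
joins $N$ to $P$ through factors. It is uniformly close to $\lambda$ when
$\delta>0$ is small. The set of factors is thus almost convex.

This set is known to be a $G_\delta$ \cite{HW1,HW2}, and the reason is short.
For $\omega\in B(H)_*$ with $\omega(1)=0$ and for $r>0$, consider the set of
those $N$ whose center contains a contraction $x$ with
$|\omega(x)|\geqslant r$. It is closed, by weak compactness of the unit ball
and continuity of the commutant. Countably many of these sets cover exactly the
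non-factors. Theorem~\ref{theo:recognition} now applies to the set of
factors.\qed

\section{An obstruction from property (T)}\label{sec:rigid}

Let $\SL_3(\bZ)\times\SL_3(\bZ)$ act on the additive group $M_3(\bZ)$ by
$(g,h)\cdot x=gxh^{-1}$, and put
$$\Gamma=M_3(\bZ)\rtimes(\SL_3(\bZ)\times\SL_3(\bZ)),\qquad
\Gamma_0=M_3(\bZ)\rtimes(\SL_3(\bZ)\times\{1\}).$$
The normal subgroup $\Gamma_0$ has property (T), see \cite{Cornulier}. So does
$\Gamma$, since $\Gamma/\Gamma_0=\SL_3(\bZ)$ has it. For $k\geqslant1$, let
$\Gamma_k\subset\Gamma$ be the inverse image of the principal congruence
subgroup of level $k$ in this quotient. Then $\Gamma_k\neq\Gamma_0$, and each
element outside $\Gamma_0$ belongs to only finitely many $\Gamma_k$.

Every $\gamma\neq1$ in $\Gamma$ has infinitely many conjugates under
$\Gamma_0$. Indeed, suppose that $\gamma=(v,g,h)$ commutes with a finite index
subgroup of $\Gamma_0$. Then $gxh^{-1}=x$ for all matrices $x$, which forces
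$g=h=1$. Next, $v$ is fixed under left multiplication by a finite index
subgroup of $\SL_3(\bZ)$, so $v=0$.

With the next section in mind, let $\Gamma$ act on a standard probability space
$(Y,\mu)$, possibly a point. We assume that $\mu$ is invariant and that
$\Gamma_0$ acts ergodically. Let $M=L^\infty(Y)\rtimes\Gamma$, with canonical
unitaries $u_\gamma$. Suppose that a vector $\sum a_\gamma u_\gamma$ of
$L^2(M)$ is invariant under conjugation by $\Gamma_0$. Then $\|a_\gamma\|_2$ is
constant on $\Gamma_0$-conjugacy classes, so $a_\gamma=0$ for $\gamma\neq1$. By
ergodicity, the vector is a scalar.

By (c), the functions $c_\gamma(N)=\|E_N(u_\gamma)\|_2^2$ are continuous on
$\Sub(M)$. The next lemma uses the rigidity argument of Connes and Jones
\cite{CJ}; see \cite{IKT} for its use with subequivalence relations.

\begin{lemm}\label{lemm:gap}
There are a finite set $\Sigma\subset\Gamma_0$ and $\delta>0$ with the
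following property. If $N\in\Sub(M)$ satisfies $c_g(N)>1-\delta$ for all
$g\in\Sigma$, then $c_\gamma(N)\neq1/2$ for all $\gamma\in\Gamma$.
\end{lemm}

\begin{proof}
In the basic construction $\langle M,e_N\rangle$ we have
$c_g(N)=\operatorname{Tr}(u_ge_Nu_g^*e_N)$. Hence $g\mapsto c_g(N)$ is a
normalized positive definite function. Let $\varepsilon=1/10$. By property (T),
we can choose $\Sigma$ and $\delta$, independently of $N$, so that the
hypothesis implies
$$\|u_g-E_N(u_g)\|_2^2=1-c_g(N)\leqslant\varepsilon^2
\qquad\text{for all }g\in\Gamma_0.$$
Since $E_N$ is an $N$-bimodule map, every unitary $v\in M$ then satisfies
$$\|E_N(u_gv)-u_gE_N(v)\|_2\leqslant2\varepsilon,\qquad
\|E_N(vu_g)-E_N(v)u_g\|_2\leqslant2\varepsilon.$$

Take $v=u_\gamma$ and $y=E_N(v)v^*$. For $g\in\Gamma_0$ we have $u_gv=vu_{g'}$,
where $g'=\gamma^{-1}g\gamma\in\Gamma_0$. Thus
$$\|u_gyu_g^*-y\|_2=\|u_gE_N(v)-E_N(v)u_{g'}\|_2\leqslant4\varepsilon.$$
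In the closed convex hull of the vectors $u_gyu_g^*$, the vector of least norm
is $\Gamma_0$-invariant. It is therefore the scalar $\tau(y)$, and
$\|y-\tau(y)\|_2\leqslant4\varepsilon$. Since
$\tau(y)=\|y\|_2^2=c_\gamma(N)$, we obtain
\[c_\gamma(N)-c_\gamma(N)^2\leqslant16\varepsilon^2<1/4.\qedhere\]
\end{proof}

To prove Theorem~\ref{theo:rigid}, let $Y$ be a point. Then $M=L(\Gamma)$ is a
$\mathrm{II}_1$ factor with property (T) \cite{CJ}. The hypothesis of
Lemma~\ref{lemm:gap} defines an open neighborhood $\mathcal O$ of
$L(\Gamma_0)$, and $L(\Gamma_k)\to L(\Gamma_0)$ by (c). Pick
$\gamma\in\Gamma_k\smallsetminus\Gamma_0$. The function $c_\gamma$ equals $0$
at $L(\Gamma_0)$, equals $1$ at $L(\Gamma_k)$, and omits the value $1/2$ on
$\mathcal O$. So no connected subset of $\mathcal O$ contains both algebras.
As this holds for all $k$, the set $\mathcal O$ contains no connected
neighborhood of $L(\Gamma_0)$.\qed

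\section{Subequivalence relations}\label{sec:relations}

Let $E$ be as in Theorem~\ref{theo:relations}, and write it as the orbit
relation of a countable group $G$ acting on $(Y,\mu)$. The space $S(E)$
consists of the Borel subequivalence relations $F\subset E$, up to null sets.
Its topology is that of convergence in measure of all the sets
$$A_{\gamma,F}=\{y\in Y:\ (y,\gamma y)\in F\},\qquad\gamma\in G.$$
It is Polish and does not depend on $G$ \cite{Kechris,LeMaitre}.

Let $K$ be the product of copies, indexed by $G$, of the weak$^*$ compact set
$L^\infty(Y;[0,1])$. As in Section~\ref{sec:seminorms}, it embeds affinely in
$\ell^1$. On indicator functions, weak$^*$ convergence is the same as
convergence in measure. So $F\mapsto(1_{A_{\gamma,F}})_\gamma$ identifies
$S(E)$ with a set of extreme points of $K$.

\subsection{Averaging along almost invariant sets}

A sequence of sets $B_n\subset Y$ is \emph{asymptotically invariant} if
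$\mu(\gamma B_n\triangle B_n)\to0$ for all $\gamma\in G$. In that case
\begin{equation}\label{eq:mixing}
1_{B_n}-\mu(B_n)\longrightarrow0\quad\text{in the weak$^*$ topology},
\end{equation}
because any cluster point is invariant and has mean zero. Assume that $E$ is
not strongly ergodic. This means that there is such a sequence with
$2c\leqslant\mu(B_n)\leqslant1-2c$, for some $c>0$. The following consequence
is standard, compare \cite{JS}.

\begin{lemm}
There are sets $B_{r,t}\subset Y$, for $r\geqslant1$ and $t\in[0,1]$, which
increase with $t$, satisfy $\mu(B_{r,t})=t$, and are such that
$\sup_t\mu(\gamma B_{r,t}\triangle B_{r,t})\to0$ as $r\to\infty$, for every
$\gamma\in G$.
\end{lemm}

\begin{proof}
Enumerate $G$ and fix $r$. Choose successively $r$ terms $B$ of the sequence
$(B_n)$, each with $\mu(\gamma B\triangle B)\leqslant r^{-2}$ for the first $r$
elements $\gamma$. By \eqref{eq:mixing}, we can also require that each term
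occupies a proportion between $c$ and $1-c$ of every atom of the partition
generated by the previous ones. The atoms of the final partition have measure
at most $(1-c)^r$. Any union $B$ of them satisfies
$\mu(\gamma B\triangle B)\leqslant1/r$ for the first $r$ elements $\gamma$.
Define $B_{r,t}$ by filling these atoms one after the other. For the same
$\gamma$, we get
$\mu(\gamma B_{r,t}\triangle B_{r,t})\leqslant1/r+2(1-c)^r$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:relations}}

Suppose first that $E$ is not strongly ergodic. Write $B=B_{r,t}$ and define
$$\lambda_r(F,F',t)=F|_{Y\smallsetminus B}\cup F'|_B\in S(E).$$
The set attached to $\gamma$ by this relation is
$$\big(A_{\gamma,F}\smallsetminus(B\cup\gamma^{-1}B)\big)\cup
\big(A_{\gamma,F'}\cap B\cap\gamma^{-1}B\big).$$
Hence $\lambda_r$ is continuous, and it equals $F$ at $t=0$ and $F'$ at $t=1$.

Let $r_j\to\infty$ and $(F_j,F_j',t_j)\to(F,F',t)$. The sets $B_{r_j,t_j}$ are
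asymptotically invariant. By \eqref{eq:mixing} and the formula above,
$\lambda_{r_j}(F_j,F'_j,t_j)$ converges in $K$ to $(1-t)F+tF'$. Thus
$\lambda_r$ converges to the affine interpolation, uniformly on compact sets.
So $S(E)$ is almost convex, and Theorem~\ref{theo:recognition} shows that it is
homeomorphic to $\ell^2$.

For the second assertion, let the group $\Gamma$ of Section~\ref{sec:rigid} act
by the Bernoulli shift on $Y=[0,1]^\Gamma$. This action is essentially free,
and $\Gamma_0$ acts ergodically. Let $E$ and $F_k$ be the orbit relations of
$\Gamma$ and $\Gamma_k$. Each $F\in S(E)$ defines a subalgebra $L(F)$ of
$L^\infty(Y)\rtimes\Gamma$, with
$$E_{L(F)}(u_\gamma)=u_\gamma1_{A_{\gamma,F}},\qquad\text{so that}\qquad
c_\gamma(L(F))=\mu(A_{\gamma,F}).$$
By Lemma~\ref{lemm:gap}, all the continuous functions
$F\mapsto\mu(A_{\gamma,F})$ omit the value $1/2$ on a fixed neighborhood of
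$F_0$. On the other hand, $\mu(A_{\gamma,F_k})$ is $1$ for $\gamma\in\Gamma_k$
and $0$ otherwise, and in particular $F_k\to F_0$. As in the proof of
Theorem~\ref{theo:rigid}, $S(E)$ is not locally connected at $F_0$. By the
first assertion, $E$ is then strongly ergodic.\qed

\section{Some remaining questions}\label{sec:questions}

Theorems \ref{theo:sub} and \ref{theo:rigid} do not describe $\Sub(M)$ for a
general $\mathrm{II}_1$ factor. We leave the following questions open.
\begin{enumerate}
\item Is $\Sub(M)$ homeomorphic to $\ell^2$ when $M$ is a free group factor, or
when $M$ has property Gamma but is not McDuff?
\item Is $\Sub(M)$ contractible for every $\mathrm{II}_1$ factor, including the
one of Theorem~\ref{theo:rigid}?
\item The closure of $\vN(H)$ in $K(B(H))$ is convex. Does it have extreme
points that are not von Neumann algebras?
\end{enumerate}

\end{document}
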